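\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{Finite reflection groups and the rational and algebraic solutions
of the Darboux-Egoroff system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
All rational and all algebraic solutions of the conformal Darboux-Egoroff
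system are determined, in every dimension $n$. Apart from elementary blocks of
size two, the solutions with finitely many branches correspond to genus zero
reflection factorizations of an element $w$ of a finite Coxeter group, together
with flags in the eigenspaces of $w$. Every such datum gives an algebraic
solution, which is found by linear algebra on a Galois covering of the line.
The group $A_1^n$ gives the rational solutions, as quotients of determinants,
and $A_1^3$ gives the solutions of the Euler top and of Painlev\'e VI found by
Aratyn and van de Leur. As an application, every quasi-Coxeter class is shown
to yield a Frobenius manifold with an algebraic prepotential.
\end{abstract}

\section{The Darboux-Egoroff system, the Euler top and Painlev\'e VI}

Let $\beta_{ij}=\beta_{ji}$, $i\ne j$, be functions on an open subset of
$X=\{u\in\C^n\,|\,u_i\ne u_j \text{ for } i\neq j\}$ and write
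$\partial_k=\partial/\partial u_k$. The conformal Darboux-Egoroff system reads
\begin{equation}
\label{DE}
\partial_k\beta_{ij}=\beta_{ik}\beta_{kj}\quad(k\ne i,j),\qquad
\sum_k\partial_k\beta_{ij}=0,\qquad
\sum_ku_k\partial_k\beta_{ij}=-\beta_{ij}.
\end{equation}
Put $B=(\beta_{ij})$, $U=\mathrm{diag}(u_1,\ldots,u_n)$, $V=[B,U]$ and
$V_i=[B,E_{ii}]$. The diagonal of $B$ plays no role. By \cite{Du1}, the system
(\ref{DE}) is equivalent to $\partial_iV=[V_i,V]$, which expresses the
compatibility of
\begin{equation}
\label{lin}
\partial_zY=\left(U+\frac Vz\right)Y,\qquad
\partial_iY=(zE_{ii}+V_i)Y .
\end{equation}

For $n\le2$ the matrix $V$ is constant. For $n=3$ the entries
$\omega_1=V_{23}$, $\omega_2=V_{31}$, $\omega_3=V_{12}$ depend only on
$x=(u_2-u_1)/(u_3-u_1)$ and obey the Euler top equations
\begin{equation}
\label{top}
\frac{d\omega_1}{dx}=\frac{\omega_2\omega_3}{x},\qquad
\frac{d\omega_2}{dx}=\frac{\omega_1\omega_3}{x(x-1)},\qquad
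\frac{d\omega_3}{dx}=\frac{\omega_1\omega_2}{1-x},
\end{equation}
which reduce to a case of Painlev\'e VI. Aratyn and van de Leur \cite{AL} gave
Wronskian formulas for a one-parameter family of rational solutions of
(\ref{top}) with $\sum\omega_i^2=-\mu^2$, for each $\mu=1,2,\ldots$. The
rational and algebraic solutions of Painlev\'e VI are classified in
\cite{DM}, \cite{Ma1}, \cite{Ma2}, \cite{LT}.

For general $n$ the closest result we know is that of Stefanov \cite{St} (see
also \cite{Mi}): the finite braid group orbits of indecomposable Stokes
matrices of size $n\ge3$ come from finite Coxeter groups. This is only a
necessary condition for a solution to be algebraic. The transcendental Chazy
solutions \cite{Ma1} satisfy it, and all the solutions of \cite{AL} share one
Stokes matrix. Cousin \cite{Co} relates finite orbits to algebraic deformations
of logarithmic connections, under hypotheses on the connection. We will
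find and construct all rational solutions of (\ref{DE}) in
Theorem~\ref{Trat}, and all algebraic ones in Theorem~\ref{Talg}.

Call a solution {\it decomposable} if $V$ is block diagonal after a renumbering
of the $u_i$. By (\ref{DE}) each block then depends only on its own variables
and solves a smaller system. Conversely, a direct sum of solutions is a
solution. It is therefore enough to classify the indecomposable solutions with
$n\ge3$.

\section{The monodromy data}
\label{Smon}

We follow \cite{JMU}, \cite{Du2}, except that the behaviour at $z=0$ is
recorded by a filtration. No assumption is made on the eigenvalues or the
Jordan form of $V$. After renumbering, a given solution is holomorphic on a
small ball in the chamber
\[
X_0=\{u\,|\,\re u_1>\re u_2>\cdots>\re u_n\}.
\]
The system (\ref{lin}) has a unique fundamental solution $Y$, defined on the
universal covering of $z\neq0$, with
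\begin{equation}
\label{asy}
Y(z)e^{-zU}\sim I+Bz^{-1}+\cdots,\qquad z\to\infty,\quad 0\le\arg z\le\pi .
\end{equation}
Since $V$ and $V_i$ are skew-symmetric, the {\it Stokes matrix}
\begin{equation}
\label{S}
S=Y(z)^TY(e^{\pi\ii}z)
\end{equation}
is independent of $z$ and $u$. Letting $z\to+\infty$ shows that $S$ is upper
triangular with unit diagonal. From (\ref{S}) we get
$Y(z)S^{-T}e^{-zU}\to I$ for $-\pi\le\arg z\le0$, and
\[
Y(e^{2\pi\ii}z)=Y(z)M,\qquad M=S^{-T}S .
\]
Identify $H=\C^n$ with the space of solutions by $x\mapsto Yx$ and put
$\chi(x,y)=x^TSy$. Then
\begin{equation}
\label{serre}
\chi(x,y)=\chi(My,x)=\chi(Mx,My).
\end{equation}
So the left and right orthogonal complements of an $M$-invariant subspace
coincide; we denote them by $\perp$. The generalized eigenspace $H_\zeta$ of
$M$ is dual to $H_{1/\zeta}$ and orthogonal to the other ones.

A {\it filtration} $F$ of $H$ is given by an adapted basis $h_1,\ldots,h_n$
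with real weights $a_1,\ldots,a_n$. The space $F^a$ (resp.\ $F^{>a}$) is
spanned by the $h_k$ with $a_k\ge a$ (resp.\ $a_k>a$). For any upper triangular
$S$ with unit diagonal, we call the pair $(S,F)$ {\it admissible} if for all $a$
\begin{itemize}
\item[(A1)] $MF^a=F^a$, and the eigenvalues of $M$ on $F^a/F^{>a}$ have
argument $2\pi a$;
\item[(A2)] $(F^a)^\perp=F^{>-a}$.
\end{itemize}

For a convergent series in terms $z^\nu(\log z)^k$, let $\ord$ be the least
value of $\re\nu$ that occurs. Let $\cL$ be the space of row vectors $\ell(z)$,
holomorphic on the universal covering of $z\ne0$ and of moderate growth at $0$,
such that
\begin{equation}
\label{L}
\ell(e^{2\pi\ii}z)=\ell(z)M,\qquad \ord(\ell x)\ge a\quad\text{for }x\in F^a .
\end{equation}
It plays the role of the point of the Grassmannian in \cite{AL}. We need two
facts from Levelt's theory of regular singular points \cite{Le}.
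\begin{itemize}
\item[(L1)] If $F$ satisfies (A1), there is an invertible matrix $Z(z)$ whose
rows are a basis of $\cL$ over the entire functions. One has
$F^a=\{x\,|\,\ord Zx\ge a\}$, the matrix $Z'Z^{-1}$ has at most a simple pole
at $0$, and $\det Z=cz^t$ with $\re t=\sum a_k$.
\item[(L2)] For a fundamental solution $Y$ of (\ref{lin}), the filtration
$F^a=\{x\,|\,\ord Yx\ge a\}$ satisfies (A1), and $Y=\Phi Z$ with $\Phi$ entire
and invertible. The matrix $V$ is conjugate to the direct sum of the operators
$\frac1{2\pi\ii}\log M$ on $F^a/F^{>a}$, with the branch whose eigenvalues have
real part $a$.
\end{itemize}
Explicitly, $Z=z^Az^L$ in an adapted basis of generalized eigenvectors with
decreasing weights in which $M$ is upper triangular. Here
$A=\mathrm{diag}(\lfloor a_k\rfloor)$, $M=e^{2\pi\ii L}$, and the eigenvalues
of $L$ have real part in $[0,1)$.

The filtration in (L2) does not depend on $u$, because the second equation in
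(\ref{lin}) is regular at $z=0$. Letting $z\to0$ in (\ref{S}) gives
$F^{>-a}\subset(F^a)^\perp$. The dimensions agree, since the spectrum of the
skew-symmetric matrix $V$ is symmetric about $0$. Thus every solution has an
admissible pair $(S,F)$.

\section{The Riemann-Hilbert problem}
\label{SRH}

The reconstruction theorem of \cite{Du2} assumes that the inverse problem is
solvable at one point $u$. We show that this always holds.

Fix an admissible pair. For $u\in X_0$ and $k\in\Z$, let $\cL_k(u)$ consist of
those $\ell\in\cL$ for which, as $z\to\infty$,
\begin{equation}
\label{Lk}
\ell e^{-zU}=O(z^k)\quad(0\le\arg z\le\pi),\qquad
\ell S^{-T}e^{-zU}=O(z^k)\quad(-\pi\le\arg z\le0).
\end{equation}
By the Malgrange-Sibuya theorem with parameters \cite{Mal}, \cite{Sa}, there
is, locally in $u$, an invertible matrix $\hat Y(z,u)$ with the following
properties. It is holomorphic for large $|z|$ and has monodromy $M$. The
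matrices $\hat Ye^{-zU}$ and $\hat YS^{-T}e^{-zU}$ have one and the same
asymptotic expansion $I+O(z^{-1})$ in the respective half planes, uniformly
in $u$.

The single-valued matrix $\hat YZ^{-1}$ is the transition function of a
holomorphic family of vector bundles $\cE_u$ on $\mathbb{P}^1$, and
\[
\cL_k(u)=H^0(\mathbb{P}^1,\cE_u(k)).
\]
In (L1) we have $\re t=0$ by (A2), and $t\in\Z$ since $\det M=1$. So $\cE_u$
has degree $0$, and it is trivial if and only if $\cL_{-1}(u)=0$.

For $\ell,\ell'\in\cL$ define
\[
\langle\ell,\ell'\rangle(z)=\ell(e^{\pi\ii}z)\,S^{-1}\ell'(z)^T .
\]
From $MS^{-1}=S^{-T}$ we obtain
\begin{equation}
\label{sym}
\langle\ell,\ell'\rangle(e^{\pi\ii}z)=\langle\ell',\ell\rangle(z),
\end{equation}
so this function is single-valued. Let $h_k$ be an adapted basis and
$\chi(h_j^*,h_k)=\delta_{jk}$. Then $h_k^*\in F^{-a_k}$ by (A2), and
\[
\langle\ell,\ell'\rangle(z)=\sum_k\big(\ell(e^{\pi\ii}z)h_k\big)
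\big(\ell'(z)h_k^*\big)
\]
has order $\ge0$. Hence $\langle\ell,\ell'\rangle$ is entire.

Suppose that $\cL_{-1}(u)\ne0$ for all $u$ in an open set. On a smaller open
set its dimension is constant, and by Grauert's theorem there is a nonzero
$\ell(z,u)\in\cL_{-1}(u)$ that is holomorphic in $u$. The two expressions in
(\ref{Lk}) have a common leading term $c(u)z^{-k}$, where $k\ge1$ and
$c=(c_1,\ldots,c_n)\not\equiv0$. As $\cL$ does not depend on $u$, it also
contains $\partial_i\ell$. For $\partial_i\ell$ the two expressions equal
$cE_{ii}z^{1-k}+O(z^{-k})$. Therefore
\[
\langle\ell,\partial_i\ell\rangle(z)=(-1)^kc_i^2\,z^{1-2k}+O(z^{-2k})
\]
in the lower half plane, and by (\ref{sym}) in the upper one too. An entire
function that tends to $0$ vanishes. So $c_i=0$ for all $i$, a contradiction.
By semicontinuity we have proved

\begin{lemma}
\label{Lgen}
For every admissible pair, $\cL_{-1}(u)=0$ outside a proper analytic subset
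$\Theta\subset X_0$.
\end{lemma}

For $u\notin\Theta$ the constant term at infinity gives an isomorphism
$\cL_0(u)\to\C^n$. Let $Y$ be the matrix whose rows correspond to the standard
basis, and define $B$ by (\ref{asy}). Then $Y=\Phi Z$ with $\Phi$ entire and
invertible, and $Y$ is meromorphic along $\Theta$ \cite{Mal}. Liouville's
theorem, applied to $\partial_zY\,Y^{-1}$ and $\partial_iY\,Y^{-1}$, gives
(\ref{lin}). Applied to $\langle Y,Y\rangle$ it gives $\langle Y,Y\rangle=I$,
whence $B=B^T$ and (\ref{S}). So $B$ is a solution with pair $(S,F)$.

If another solution has the same pair, the rows of its matrix $Y$ lie in
$\cL_0(u)$ and have the same constant terms. The two solutions then coincide.
This gives

\begin{proposition}
\label{PRH}
Every local solution of (\ref{DE}) in $X_0$ extends meromorphically to $X_0$.
The map $V\mapsto(S,F)$ is a bijection from these solutions onto the set of all
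admissible pairs.
\end{proposition}

In particular, if $S$ is block diagonal and $F$ is a direct sum of filtrations
on the blocks, then the solution is decomposable.

\section{Braid transformations}
\label{Sbraid}

The system (\ref{DE}) is invariant under renumbering and under rotations
$u\mapsto e^{\ii\phi}u$, and the images of $X_0$ cover $X$. By
Proposition~\ref{PRH}, a solution therefore continues meromorphically along
every path in $X$. We recall Dubrovin's description of its branches \cite{Du1},
\cite{Du2}.

Put $(x,y)=\chi(x,y)+\chi(y,x)$. Call a basis $b=(v_1,\ldots,v_n)$ of $H$
{\it triangular} if its Gram matrix $S_b=(\chi(v_i,v_j))$ is upper triangular
with unit diagonal. The braid group acts from the right on such bases by
\begin{equation}
\label{mut}
b\sigma_i=(\ldots,v_{i-1},\ v_{i+1},\ v_i-sv_{i+1},\ v_{i+2},\ldots),
\qquad s=(v_i,v_{i+1}).
\end{equation}
This action commutes with the isometries of $\chi$.

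Analytic continuation leaves $H$, $\chi$ and $F$ unchanged. At a general point
of a wall $\re u_i=\re u_{i+1}$, the normalized solutions of the two adjacent
chambers have the same asymptotics for $\epsilon\le\arg z\le\pi-\epsilon$, with
$\epsilon$ small. So they differ by adding a multiple of one of $v_i,v_{i+1}$
to the other. After renumbering, triangularity forces the new basis to be
$b\sigma_i^{\pm1}$. The two signs correspond to the two signs of
$\mathrm{Im}(u_i-u_{i+1})$.

Let $\cB$ be the orbit of the standard basis. Then the branches of the solution
on the $n!$ chambers have as their pairs the forms of $(\chi,F)$ in the bases
$b\in\cB$. Two bases give the same pair if and only if the linear map taking
one to the other preserves $\chi$ and $F$.

Since $\sigma_i$ moves $v_{i+1}$ to the left without changing it, we have:
\begin{equation}
\label{front}
\text{every subsequence of a basis in $\cB$ is the beginning of a basis
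in $\cB$.}
\end{equation}

Let $\rho_j(x)=x-(x,v_j)v_j$ be the reflection in $v_j$. On the $\rho_j$,
formula (\ref{mut}) is the Hurwitz move
$(\rho_i,\rho_{i+1})\mapsto(\rho_{i+1},\rho_{i+1}\rho_i\rho_{i+1})$, which
preserves their product. The last vector of $b\sigma_1\cdots\sigma_{n-1}$ is
$v'=-\rho_n\cdots\rho_1v_1$. By triangularity $\chi(v',x)=\chi(x,v_1)$ for all
$x$, so $v'=Mv_1$. Using (\ref{front}) we recover the classical identities
\begin{equation}
\label{cox}
M=-\rho_n\cdots\rho_1,\qquad b\,(\sigma_1\cdots\sigma_{n-1})^n=Mb .
\end{equation}

The move $\sigma_i$ changes $s$ into $-s$. Hence $b\sigma_i^{2k}=\gamma^kb$,
where the linear map $\gamma$ fixes $v_j$ for $j\ne i,i+1$ and
\begin{equation}
\label{gamma}
\gamma v_i=v_i-sv_{i+1},\qquad \gamma v_{i+1}=sv_i+(1-s^2)v_{i+1}.
\end{equation}
Write $s=2\cos\theta$. On the plane $P$ spanned by $v_i,v_{i+1}$ the
eigenvalues of $\gamma$ are $-e^{\pm2\ii\theta}$.

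If the solution has finitely many branches, then $\gamma^k$ preserves $\chi$
and $F$ for some $k\ge1$. If it is single-valued, we can take $k=1$, because
$\sigma_i^2$ is a pure braid. Suppose that $\gamma^k-1$ is invertible on $P$,
and let $P'$ be the span of the other $v_j$. Then $P$ and $P'$ are
$\chi$-orthogonal on both sides. The projection onto $P$ along $P'$ is a
polynomial in $\gamma^k$, so it preserves $F$. Thus the solution is
decomposable. Together with (\ref{front}) this proves

\begin{lemma}
\label{Lsplit}
Consider an indecomposable solution with $n\ge3$. If it is single-valued, then
$S=I$. If it has finitely many branches, then $(v_i,v_j)\in2\cos\pi\Q$ for all
$i,j$ and all bases in $\cB$.
\end{lemma}

\section{The case $S=I$}
\label{Srat}

Trivial Stokes matrices are a known source of rational solutions \cite{BS}, and
determinants of the kind below come from the Grassmannian construction of
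\cite{LM}, \cite{AL1}, \cite{AL}. The previous sections show that this
construction never degenerates, that it is injective, and that it is complete.

For $S=I$ we have $M=I$, and $\chi$ is the standard symmetric form. An
admissible filtration has integer weights
\begin{equation}
\label{mu}
\mu_1\ge\cdots\ge\mu_n,\qquad \mu_{n+1-c}=-\mu_c .
\end{equation}
It is determined by the flag of isotropic subspaces $F^a$, $a>0$, and any
isotropic flag of the right dimensions is allowed. Let $(n_{jc})$ be a matrix
whose columns form an adapted basis. Put $m=\mu_1$. If $m=0$, the solution is
zero, so let $m\ge1$.

For $\ell\in\cL_0(u)$ the row $z^m\ell e^{-zU}$ is entire and $O(z^m)$. Its
components are thus polynomials $\sum_{q=0}^my_{jq}z^q$. Condition (\ref{L})
becomes
\begin{equation}
\label{T}
\sum_{j,q}y_{jq}T_{(j,q),(c,p)}=0\quad(0\le p<m+\mu_c),\qquad
T_{(j,q),(c,p)}=n_{jc}\frac{u_j^{p-q}}{(p-q)!},
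\end{equation}
where the entries with $p<q$ are zero. The rows with $0\le q<m$ form a square
matrix of size $nm$. Let $\tau(u)$ be its determinant, and let $\tau_{ij}(u)$
be the determinant in which row $(j,m-1)$ is replaced by row $(i,m)$.

The polynomial $\tau$ is homogeneous of degree
$\sum_c\binom{m+\mu_c}2-n\binom m2=\frac12\sum_c\mu_c^2$. It vanishes at $u$
exactly when $\cL_{-1}(u)\ne0$, so $\tau\not\equiv0$ by Lemma~\ref{Lgen}. Row
$i$ of $Y$ has $y_{jm}=\delta_{ij}$ and $y_{j,m-1}=\beta_{ij}$. Now Cramer's
rule, Proposition~\ref{PRH} and Lemma~\ref{Lsplit} yield

\begin{theorem}
\label{Trat}
For all weights (\ref{mu}), not all zero, and every isotropic flag of that
type, $\tau$ is a nonzero polynomial of degree $\frac12\sum\mu_c^2$ and
\begin{equation}
\label{rat}
\beta_{ij}=-\frac{\tau_{ij}}{\tau}
\end{equation}
is a rational solution of (\ref{DE}), for which $V$ has the eigenvalues
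$\mu_c$. Different weights or flags give different solutions. Every
single-valued meromorphic solution on $X$, and in particular every rational
solution, is a direct sum of solutions (\ref{rat}) and of blocks of size at
most two with constant $V$.
\end{theorem}

For $n=3$ the weights are $(\mu,0,-\mu)$ and the flag is a point of the conic
$n_{11}^2+n_{21}^2+n_{31}^2=0$. The construction of \cite{AL} uses the points
with no zero coordinate. The other six points give decomposable, hence
constant, solutions of (\ref{top}). So the families of \cite{AL} contain, up to
signs, all nonconstant rational solutions of the Euler top.

\section{The reflection group}
\label{Sgroup}

In this section the solution is indecomposable, $n\ge3$, and there are finitely
many branches. Proposition~\ref{Pfin} below is Stefanov's theorem \cite{St},
which he obtains by an induction through the finite Coxeter groups. We give a
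short uniform proof, based on the transfer homomorphism of group theory.

Let $H'$ be spanned by the first $m$ vectors of a basis in $\cB$. Let $M'$ be
the operator defined on $H'$ by (\ref{serre}), and let $\cB'$ be the orbit of
these vectors under the braid group on $m$ strands. The set $\mathcal{O}$ of
Gram matrices $S_b$, $b\in\cB'$, is finite.

Take an eigenvalue $\zeta$ of $M'$, of multiplicity $d$, and a generator $e$ of
the line $\Lambda^dH'_\zeta\subset\Lambda^dH'$. For $b\in\cB'$ let $\|e\|_b$ be
the length of $e$ in the Hermitian metric for which $b$ is orthonormal. For a
braid $g$ put
\[
\eta(b,g)=\log\|e\|_{bg}-\log\|e\|_b .
\]
Two bases with the same Gram matrix differ by an isometry of $\chi$. This
isometry commutes with $M'$ and with the braid action, and so multiplies $e$ by
a scalar. Hence $\eta(b,g)$ depends only on $S_b$ and $g$. Since
$\eta(b,gg')=\eta(b,g)+\eta(bg,g')$ and $g$ permutes $\mathcal{O}$, the sum
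\[
\eta(g)=\sum_{S_b\in\mathcal{O}}\eta(b,g)
\]
is a homomorphism from the braid group to $\R$.

By Lemma~\ref{Lsplit} the eigenvalues of the map (\ref{gamma}) have modulus
$1$, so $\|\gamma^{\pm k}\|=O(k)$. Therefore
$2k\,\eta(\sigma_i)=\eta(\sigma_i^{2k})=O(\log k)$, and $\eta=0$. On the other
hand (\ref{cox}) gives
\[
\eta\big((\sigma_1\cdots\sigma_{m-1})^m\big)=-|\mathcal{O}|\,d\log|\zeta| .
\]
Thus $|\zeta|=1$. The real polynomial $\det(S_b+tS_b^T)=\det(M'+t)$ equals $1$
at $t=0$ and has no zero in $[0,1)$. Consequently $\det(S_b+S_b^T)\ge0$. By
(\ref{front}) all principal minors of $S+S^T$ are nonnegative, so $S+S^T$ is
positive semidefinite.

Introduce
\[
K=\ker(S+S^T)=\ker(M+1),\qquad \h=H/K,\qquad r=\dim\h .
\]
Write $\bar x$ for the class of $x\in H$, and $\alpha_j$ for the class of the
$j$-th standard basis vector. The real span of the $\alpha_j$ is Euclidean and
$(\alpha_j,\alpha_j)=2$. Let $W$ be the group generated by the corresponding
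reflections $\rho_j$ on $\h$.

The entries of $S$ are algebraic integers in a number field. Every Galois
conjugate of $S$ again has a finite orbit with off-diagonal entries in
$2\cos\pi\Q$. The argument above used nothing else, so all conjugates of
$S+S^T$ are positive semidefinite. For $g\in W$ the numbers
$(g\alpha_i,\alpha_j)$ are integers of the same field, and by the
Cauchy-Schwarz inequality all their conjugates lie in $[-2,2]$. There are only
finitely many such integers, and these numbers determine $g$. Hence

\begin{proposition}
\label{Pfin}
$S+S^T$ is the Gram matrix of roots $\alpha_1,\ldots,\alpha_n$ whose
reflections generate a finite real reflection group $W$.
\end{proposition}

The group $W$ may be reducible although the solution is indecomposable. In
Section~\ref{Srat} it is $A_1^n$.

\section{Subspaces $D_p$}
\label{SD}

We keep the assumptions of Section~\ref{Sgroup} and determine $F$. Call
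$\delta\in K$ a {\it vanishing vector} if $\delta=v_i-\varepsilon v_{i+1}$,
$\varepsilon=\pm1$, for some basis in $\cB$.

We use two facts about a product of reflections in a finite real reflection
group. It is a shortest factorization if and only if the roots are linearly
independent (Carter's lemma \cite{Ca}). If it is not a shortest one, then
Hurwitz moves transform it into a product whose first two factors are equal
\cite[Corollary 1.4]{LR}.

Let $H'$ be the span of $m$ vectors of a basis in $\cB$. We show by induction
on $m$ that $K\cap H'$ is spanned by vanishing vectors. By (\ref{front}) the
vectors may be taken to be $v_1,\ldots,v_m$. If their classes in $\h$ are
independent, then $K\cap H'=0$. Otherwise, after a braid on the first $m$
strands, we have $\bar v_1=\varepsilon\bar v_2$. Then
$\delta=v_1-\varepsilon v_2$ is a vanishing vector and
\[
K\cap H'=\C\delta+K\cap\mathrm{span}(v_2,\ldots,v_m),
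\]
which completes the induction. In particular, the vanishing vectors span $K$.

Let $\delta=v_i-\varepsilon v_{i+1}$ be a vanishing vector, so that
$s=2\varepsilon$. Triangularity and $\chi(x,\delta)=-\chi(\delta,x)$ give
\[
\chi(v_i,\delta)=-1,\qquad\chi(v_{i+1},\delta)=-\varepsilon,\qquad
\chi(v_j,\delta)=0\quad(j\ne i,i+1).
\]
By (\ref{gamma}), $\gamma x=-x-2\chi(x,\delta)\delta$ on the plane $P$. Hence
on all of $H$
\[
\gamma^{2k}x=x+4k\,\chi(x,\delta)\,\delta .
\]
For some $k\ge1$ this map preserves $F$.

Suppose that $\delta\notin F^{>0}$. Then $\chi(x,\delta)=0$ for all
$x\in F^{>0}$, and (A2) gives $\delta\in F^0$. So $M$ has the eigenvalue $-1$
on $F^0/F^{>0}$, contrary to (A1). We conclude:

\begin{lemma}
\label{LK}
For an indecomposable solution with $n\ge3$ and finitely many branches,
$K\subset F^{>0}$.
\end{lemma}

From now on let $\alpha_1,\ldots,\alpha_n$ be arbitrary vectors of squared
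length $2$ that span a Euclidean space of dimension $r$ and whose reflections
generate a finite group $W$. Define $S$ by $S_{ij}=(\alpha_i,\alpha_j)$ for
$i<j$, so that $\h$ is the complexification of this space. We list the
admissible filtrations with $K\subset F^{>0}$. Put
\[
w=\rho_1\cdots\rho_n\in W,\qquad
\h_p=\ker(w-e^{-2\pi\ii p})\quad(p\in\Q).
\]
The form $(\ ,\ )$ makes $\h_p$ dual to $\h_{-p}$. By (\ref{cox}), $M$ acts on
$\h$ as $-w^{-1}$. The operator $1+M$ induces an injection $\iota:\h\to H$, and
by (\ref{serre})
\begin{equation}
\label{iota}
\chi(\iota y,x)=(y,\bar x),\qquad \overline{\iota y}=(1-w^{-1})y .
\end{equation}
Hence $\iota\h=K^\perp$ and $\iota\h_0=K\cap K^\perp$. The space $F^{>0}$ is
isotropic by (A2). So $K\subset F^{>0}$ forces $K=\iota\h_0$, which is
equivalent to the {\it genus zero condition}
\begin{equation}
\label{g0}
n=r+\dim\ker(w-1).
\end{equation}

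Assume (\ref{g0}). For $p\notin\Z$ and $\zeta=-e^{2\pi\ii p}$, the map $\iota$
identifies $\h_p$ with $H_\zeta$, and $M$ is scalar there. For $\zeta=-1$ we
have $H_{-1}/K=\h_0$, and $K^\perp\cap H_{-1}=K$ by (\ref{iota}). Thus
$K\subset F^{>0}$ implies $F^{>0}\cap H_{-1}=K$.

An $M$-invariant filtration is the direct sum of its intersections with the
$H_\zeta$. By (A1) the weights on $H_\zeta$, $\zeta=-e^{2\pi\ii p}$, lie in
$p+\frac12+\Z$. Our filtration is therefore described by subspaces
$D_p\subset\h_p$, $p\in\Q\setminus\{0\}$, through
\begin{equation}
\label{FD}
F^{p+\frac12}\cap H_\zeta=
\begin{cases}
\iota D_p,& p\ne0,-1,-2,\ldots,\\
K,&p=0,\\
\{x\in H_{-1}\,|\,\bar x\in D_p\},&p=-1,-2,\ldots.
\end{cases}
\end{equation}
Any subspaces of this form are $M$-invariant. Condition (A2) says that the
spaces (\ref{FD}) for $p$ and $-p$ are each other's annihilators. By
(\ref{iota}), formula (\ref{FD}) thus defines an admissible filtration if and
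only if
\begin{equation}
\label{flag}
\begin{gathered}
D_{p+1}\subset D_p\quad(p\ne0,-1),\qquad D_p=0\quad(p\gg0),\\
D_{-p}=\{y\in\h_{-p}\,|\,(y,D_p)=0\}.
\end{gathered}
\end{equation}
We call such a collection a {\it flag system}. We have shown

\begin{proposition}
\label{PD}
Admissible filtrations with $K\subset F^{>0}$ exist if and only if (\ref{g0})
holds. In that case (\ref{FD}) puts them in bijection with the flag systems.
\end{proposition}

The {\it standard} flag system has $D_p=0$ for $p>0$ and $D_p=\h_p$ for $p<0$.
The flag systems with given dimensions form a compact variety. It is the
product of one flag variety of $\h_p$ for each $0\le p<\frac12$ and one variety
of isotropic flags in $\h_{1/2}$.

\section{Functions on Galois coverings}
\label{Sfun}

Fix roots that satisfy (\ref{g0}) and a flag system. We now construct the
corresponding solution and find that it is algebraic. The models for the
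construction are the Laplace transform of \cite{BJL}, \cite{Du2} and the
formulas for Hurwitz spaces in \cite{Du1}, \cite{KK}, \cite{Sh}, which concern
the symmetric group.

For $u\in X_0$, cut the $\lambda$-plane along the rays $u_j-\ii\R_{\ge0}$ and
take $-\frac\pi2<\arg(\lambda-u_j)<\frac{3\pi}2$. Consider holomorphic
$\h$-valued functions $f$ on the cut plane, of polynomial growth at infinity,
with
\begin{equation}
\label{jump}
f_{\rm left}=\rho_jf_{\rm right}\ \text{ on the $j$-th cut},\qquad
f=O(|\lambda-u_j|^{-1/2})\ \text{ near }u_j .
\end{equation}
They are $W$-equivariant rational functions on the Galois covering
$C_u\to\mathbb{P}^1$ with group $W$ and monodromy $\rho_j$ at $u_j$. Near $u_j$
the component of $f$ orthogonal to $\alpha_j$ is holomorphic, and
\begin{equation}
\label{loc}
(f,\alpha_j)=c_j(f)(\lambda-u_j)^{-1/2}+d_j(f)(\lambda-u_j)^{1/2}+\cdots .
\end{equation}
Near $\ii\infty$, where we take $\arg\lambda=\frac\pi2$, the function $f$ is
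given by a convergent Puiseux series
\[
f_\infty(\lambda)=\sum_p\xi_p\lambda^p .
\]
Crossing all cuts from right to left gives
$f_\infty(\lambda)=wf_\infty(e^{2\pi\ii}\lambda)$, so $\xi_p\in\h_p$. Define
\begin{equation}
\label{A}
\cA(u)=\{f\,|\,\xi_p\in D_p\ \text{ for all }p\ne0\}.
\end{equation}

We first estimate the dimension of $\cA(u)$. Choose an integer $m\ge1$ with
$D_p=0$ for $p>m$. The functions (\ref{jump}) with $f=O(\lambda^m)$ are the
sections of a vector bundle of rank $r$ on $\mathbb{P}^1$. Its degree is minus
the sum of the local exponents, that is,
\[
\frac n2+\sum_{m-1<p\le m}p\dim\h_p
=\frac n2+rm-\frac{r-\dim\h_0}2=rm+n-r .
\]
Here we used $\dim\h_p=\dim\h_{-p}$ and (\ref{g0}). By Riemann-Roch there are
at least $rm+n$ independent sections. By (\ref{flag}), the number of linear
conditions that (\ref{A}) imposes on them is
\[
\sum_{0<|p|\le m}\dim(\h_p/D_p)=\sum_{0<p\le m}\dim\h_p=rm .
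\]
Hence
\begin{equation}
\label{dim}
\dim\cA(u)\ge n .
\end{equation}

Next we map $\cA(u)$ into $\cL_0(u)$. For $f\in\cA(u)$ define rows $\ell$ and
$\tilde\ell$ by
\begin{equation}
\label{lap}
\begin{aligned}
\ell_j(z)&=\frac{z^{1/2}}{\ii\sqrt\pi}\int_{u_j}^{u_j+\ii\infty}
e^{z\lambda}(f,\alpha_j)\,d\lambda,& 0&<\arg z<\pi,\\
\tilde\ell_j(z)&=\frac{z^{1/2}}{\ii\sqrt\pi}\int_{u_j}^{u_j-\ii\infty}
e^{z\lambda}(f_{\rm left},\alpha_j)\,d\lambda,& -\pi&<\arg z<0 .
\end{aligned}
\end{equation}
The rays can be turned through a small angle without meeting another $u_k$. So
these functions extend to the closed half planes, with moderate growth at
$z=0$. By Watson's lemma both $\ell_j$ and $\tilde\ell_j$ have there the
expansion
\begin{equation}
\label{wat}
e^{zu_j}\Big(c_j(f)-\frac{d_j(f)}{2z}+\cdots\Big).
\end{equation}

To continue $\ell_j$ in $z$, we lead the path from $u_j$ to a distant point
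$\ii R$ and turn its tail, outside a large disc, to the direction
$\arg\lambda=\pi-\arg z$. For $\arg z=-\frac\pi2$ the path descends to the left
of all cuts. It collapses to the left bank of cut $j$ and loops around the cuts
$k>j$. On cut $k$ we have
\[
(f_{\rm left}-f_{\rm right},\alpha_j)
=(f_{\rm left},\alpha_k)(\alpha_k,\alpha_j),
\]
and so $\ell_j=\tilde\ell_j+\sum_{k>j}S_{jk}\tilde\ell_k$.

For $\arg z=\frac{3\pi}2$ the path descends to the right of all cuts. It
collapses to the right bank of cut $j$ and oppositely oriented loops around the
cuts $k<j$. Each term acquires a minus sign, which the change of sign of
$z^{1/2}$ cancels. Thus
\begin{equation}
\label{mon}
\ell(z)=\tilde\ell(z)S^T,\qquad
\ell(e^{2\pi\ii}z)=\tilde\ell(z)S=\ell(z)M .
\end{equation}

It remains to check the orders in (\ref{L}). For $x\in H$,
\begin{equation}
\label{tail}
\ell(z)x=\frac{z^{1/2}}{\ii\sqrt\pi}\left(
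\int_{\ii R}^{\infty}e^{z\lambda}(f_\infty,\bar x)\,d\lambda
+\text{an entire function of }z\right).
\end{equation}
Add the values at $z>0$ and at $e^{2\pi\ii}z$. The entire terms cancel, and the
two tails join to a Hankel contour. Hankel's formula for $1/\Gamma$ gives
\begin{equation}
\label{hankel}
\ell(z)\,\iota y=2\sqrt\pi\sum_q\frac{(\xi_{-q},y)}{\Gamma(q)}\,z^{q-1/2},
\qquad y\in\h .
\end{equation}
We go through the three cases of (\ref{FD}).

{\bf 1)} Let $y\in D_p$ with $p\ne0,-1,\ldots$. Only $q\in p+\Z$ contributes to
(\ref{hankel}). For $q\le p$, either $1/\Gamma(q)=0$, or $y$ lies in $D_q$ and
is orthogonal to $\xi_{-q}\in D_{-q}$. So $\ord(\ell\,\iota y)\ge p+\frac12$.

{\bf 2)} Let $y\in\h_0$. Only $q=1,2,\ldots$ contribute. So
$\ord(\ell x)\ge\frac12$ for $x\in K=\iota\h_0$.

{\bf 3)} Let $x\in H_{-1}$ and $\bar x\in D_p$, with $p$ a negative integer.
Then $(\xi_{-q},\bar x)=0$ for all $q\le p$, so
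$(f_\infty,\bar x)=O(\lambda^{-p-1})$. The integral in (\ref{tail}) is
$O(z^p)$ as $z\to0$, and $\ord(\ell x)\ge p+\frac12$.

Hence $\ell\in\cL$, and (\ref{wat}), (\ref{mon}) show that $\ell\in\cL_0(u)$.
The map $f\mapsto\ell$ is injective, because the Laplace transform is injective
and the $\alpha_j$ span $\h$. For $u\notin\Theta$ we have $\dim\cL_0(u)=n$, so
by (\ref{dim}) the map is an isomorphism. There is therefore a unique
$f_i\in\cA(u)$ with $c_j(f_i)=\delta_{ij}$. Its transform is row $i$ of $Y$.
Comparing (\ref{wat}) with (\ref{asy}) gives $\beta_{ij}=-\frac12d_j(f_i)$.

By the Riemann existence theorem, the curves $C_u$ with their $W$-action form
an algebraic family over a variety \'etale over $X$. So the space of functions
(\ref{jump}) with $f=O(\lambda^m)$ is defined over the algebraic closure of
$\C(u)$, and so are the linear maps $c_j$, $d_j$, $\xi_p$ on it. The function
$f_i$ is the unique solution of a linear system over that field. Hence all its
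Puiseux coefficients, among them $\beta_{ij}$, are algebraic in $u$.

Finally, $M$ is scalar on each $F^a/F^{>a}$, so by (L2) the matrix $V$ is
diagonalizable. Together with Propositions~\ref{PRH}, \ref{Pfin}, \ref{PD} and
Lemma~\ref{LK}, this proves the main result.

\begin{theorem}
\label{Talg}
{\rm(a)} Let $\alpha_1,\ldots,\alpha_n$ be vectors of squared length $2$ that
span a Euclidean space of dimension $r$. Assume that their reflections $\rho_j$
generate a finite group and that $w=\rho_1\cdots\rho_n$ satisfies
\[
n=r+\dim\ker(w-1).
\]
Let $(D_p)$ be any flag system (\ref{flag}). Then for generic $u\in X_0$ the
space (\ref{A}) contains unique functions $f_1,\ldots,f_n$ with
$c_j(f_i)=\delta_{ij}$, and the expansions
\[
(f_i,\alpha_j)=-2\beta_{ij}(u)\,(\lambda-u_j)^{1/2}
+O\big((\lambda-u_j)^{3/2}\big),\qquad i\ne j,
\]
define an algebraic solution of (\ref{DE}). The matrix $V$ is diagonalizable,
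and its eigenvalues are the rational weights of (\ref{FD}). Two sets of data
$(\alpha_j,D_p)$ give the same solution on $X_0$ if and only if they are
isometric.

{\rm(b)} Every indecomposable solution of (\ref{DE}) with $n\ge3$ and finitely
many branches is one of the solutions in {\rm(a)}.

Consequently, a solution is algebraic if and only if it has finitely many
branches. The algebraic solutions are exactly the direct sums of the solutions
in {\rm(a)} and of blocks of size two with constant $V$.
\end{theorem}

\begin{remark}
\rm For a given finite reflection group $W$, the elements $w$ that occur are
the parabolic quasi-Coxeter elements, by their characterization in \cite{DLM}.
For $n=3$ the groups $A_3$, $B_3$, $H_3$ give the solutions of \cite{DM}, the
dihedral groups give the algebraic Picard solutions of \cite{Ma1}, and $A_1^3$
gives the solutions of \cite{AL}. The Chazy solutions have $W=A_1$ and violate
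(\ref{g0}).
\end{remark}

We apply the theorem to Frobenius manifolds. An element $w$ of a finite
reflection group $W$ of rank $n$ is {\it quasi-Coxeter} if it is a product of
$n$ reflections that generate $W$. Dubrovin conjectured that the irreducible
semisimple algebraic Frobenius manifolds with positive degrees correspond to
the classes of such elements (see \cite{Di}, \cite{Se}). Manifolds have been
constructed for Coxeter classes \cite{Du1}, for regular classes in Weyl groups
\cite{Di}, and in further examples \cite{Se}. We read ``irreducible'' as
indecomposability of $V$. We treat degrees in $(0,1]$, where the coordinate
along the unit has degree $1$, and make no claim about larger degrees.

By \cite[Lecture 3]{Du1}, a semisimple Frobenius manifold with diagonalizable
grading is given locally by a solution $V$ and a fundamental solution
$(\psi_{ia})$ of $\partial_i\psi=V_i\psi$. The columns must be eigenvectors of
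$V$, with eigenvalues $\mu_a$ (in no particular order), and $\psi_{i1}\ne0$ for
all $i$. The flat coordinates and the third derivatives of the prepotential are
\begin{equation}
\label{frob}
dt_a=\sum_i\psi_{i1}\psi_{ia}\,du_i,\qquad
c_{abc}=\sum_i\frac{\psi_{ia}\psi_{ib}\psi_{ic}}{\psi_{i1}} .
\end{equation}
The degrees are $1+\mu_1+\mu_a$. They all lie in $(0,1]$ if and only if the
$\mu_a$ are real, $\mu_1$ is the smallest, and $\mu_1>-\frac12$.

Suppose that such a manifold is irreducible, $n\ge3$, and the prepotential is
algebraic. The $u_i$ are the eigenvalues of multiplication by the Euler field,
so they are algebraic in $t$. Then
$\psi_{i1}^2=\langle\partial_i,\partial_i\rangle$ and
$\beta_{ij}=\partial_j\psi_{i1}/\psi_{j1}$ are algebraic in $u$, and
Theorem~\ref{Talg}(b) applies. All weights lie in $(-\frac12,\frac12)$. So
$K=0$, the element $w$ is quasi-Coxeter, and the flag system is the standard
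one. Its filtration splits whenever $S$ does, so $W$ is irreducible.

Conversely, take a quasi-Coxeter element of an irreducible $W$, a generating
factorization into $n$ reflections, and the standard flag system. The solution
is indecomposable, because $S$ is. The columns of $\psi$ are the leading
coefficients at $z=0$ of the solutions $Y\iota y$ with $y\in\h_p$, $-1<p<0$.
They have the eigenvalues $p+\frac12$ and are algebraic by (\ref{hankel}). No
component of a column vanishes identically, since
$\partial_j\psi_{ia}=\beta_{ij}\psi_{ja}$ and $V$ is indecomposable.

Let the first column belong to the smallest eigenvalue. The $t_a$ have positive
degrees. The prepotential has degree $3+2\mu_1>2$, so its first and second
derivatives have positive degrees as well. Euler's identity for homogeneous
functions thus expresses all of them algebraically through (\ref{frob}).

The Hurwitz action is transitive on the shortest factorizations of a
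quasi-Coxeter element \cite{BGRW}. Changing the signs of roots conjugates $V$
by a diagonal matrix of signs. Both operations preserve $(W,w)$. We obtain

\begin{corollary}
Let $n\ge3$, and consider the irreducible semisimple Frobenius manifolds of
dimension $n$ with diagonalizable grading, degrees in $(0,1]$ and an algebraic
prepotential. Up to analytic continuation, renumbering and signs, their
solutions $V$ are in bijection with the isometry classes of pairs $(W,w)$,
where $W$ is an irreducible finite reflection group of rank $n$ and $w\in W$ is
quasi-Coxeter. In particular, every such class, regular or not, is realized by
an algebraic prepotential.
\end{corollary}

We end with two examples. The quasi-Coxeter class $E_8(a_8)$ has characteristic
polynomial $(t^2-t+1)^4$ \cite{Ca}. It therefore carries six-parameter families
of algebraic solutions with $n=8$, parametrized by the complete flags in
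$\C^4$.

For $W=A_1^n$ and weights in $\{1,0,-1\}$, the flag is a single isotropic
subspace. Write it as the column span of an $n\times k$ matrix $N$ of rank $k$
with $N^TN=0$. Then (\ref{T}) says that $BUN=-N$ and that $B$ vanishes on
$\ker N^T$, so
\[
B=-N\,(N^TUN)^{-1}N^T .
\]
For $N=(\sqrt{b-1},1,\sqrt{-b})^T$ and $u=(0,x,1)$ this is the solution of
\cite{AL} with $\mu=1$:
\[
\omega_1=\frac{\sqrt{-b}\,(1-x)}{b-x},\qquad
\omega_2=-\frac{\sqrt{-b}\sqrt{b-1}}{b-x},\qquad
\omega_3=\frac{\sqrt{b-1}\,x}{b-x}.
\]

\end{document}
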